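\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Endpoint multilinear restriction]{The endpoint multilinear restriction estimate for convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the endpoint case of the multilinear restriction conjecture of Bennett, Carbery, and Tao for convex hypersurfaces in every dimension. The result applies to the sphere, the paraboloid, and the cone. The proof is based on the Alexandrov-Bakelman-Pucci method.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a compact subset of an embedded $C^2$ hypersurface in $\R^n$, with surface measure $\sigma$. The extension operator of $S$ is given by
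\[E_S f(x) := \int_S e^{i\langle x,\xi\rangle} \, f(\xi) \, d\sigma(\xi).\]
We call $S$ convex if, near each point of $S$, the hypersurface is the graph of a convex function over its tangent plane, for one of the two choices of normal. The curvature is allowed to vanish. We call $S_1,\dots,S_k$ transversal if the normal vectors at $\xi_1,\dots,\xi_k$ are linearly independent whenever $\xi_j \in S_j$ for each $j$.

The main result of this paper is the following estimate.

\begin{theorem}
\label{main}
Let $2 \leq k \leq n$, and let $S_1,\dots,S_k \subset \R^n$ be convex and transversal. There is a constant $C$, depending only on $S_1,\dots,S_k$, such that
\[\Big\| \prod_{j=1}^k E_{S_j} f_j \Big\|_{L^{\frac{2}{k-1}}(\R^n)} \leq C \prod_{j=1}^k \|f_j\|_{L^2(S_j)}\]
for all $f_j \in L^2(S_j)$.
\end{theorem}

Taking $k=n$ and letting each $S_j$ lie in the paraboloid gives an estimate for the Schr\"odinger equation.

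\begin{corollary}
Let $Q_1,\dots,Q_{d+1} \subset \R^d$ be compact sets such that no affine hyperplane meets all of them. If $g_j \in L^2(\R^d)$ and $\hat{g}_j$ is supported in $Q_j$, then
\[\Big\| \prod_{j=1}^{d+1} e^{it\Delta} g_j \Big\|_{L^{\frac{2}{d}}(\R^{d+1})} \leq C \prod_{j=1}^{d+1} \|g_j\|_{L^2(\R^d)},\]
where $C$ depends only on $Q_1,\dots,Q_{d+1}$.
\end{corollary}

For $k=n$, the inequality in Theorem \ref{main} is the endpoint case of the multilinear restriction conjecture of J.~Bennett, A.~Carbery, and T.~Tao \cite{BCT}. These authors proved it on balls of radius $R$ with a loss of $R^\epsilon$. L.~Guth \cite{Guth} established the endpoint of the corresponding Kakeya estimate, and this reduces the loss to a power of $\log R$ (cf. \cite{Bennett}, \cite{Zhang}). For exponents strictly greater than $\frac{2}{n-1}$, the loss was removed by T.~Tao \cite{Tao}; see \cite{Bourgain-Guth} for earlier work in the curved case. The endpoint itself is classical for $k=2$, and for hyperplanes it is the Loomis-Whitney inequality. To our knowledge, it was open for the sphere and the paraboloid whenever $k=n \geq 3$. One route to it leads through the Mizohata-Takeuchi conjecture (cf. \cite{CHV}), but that conjecture was disproved by H.~Cairo \cite{Cairo}.

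The conjecture in \cite{BCT} makes no convexity assumption, and we do not settle it for saddle-shaped hypersurfaces. Convexity of the hypersurfaces is essential in only one step of our argument, namely Lemma \ref{flat.base}.

Our proof does not use the multilinear Kakeya inequality. Its place is taken by a determinant inequality. We write $B^n$ for the unit ball and $\langle A,B\rangle = \operatorname{tr}(AB)$ for symmetric matrices. A function $\phi:\R^n \to \R$ is called admissible if it is smooth and convex and $|\nabla \phi| \leq 1$.

\begin{theorem}
\label{abp}
Let $n \geq 2$, and let $A$ be a continuous field of positive semidefinite symmetric matrices on $\R^n$. Suppose that $\int_{\R^n} \langle A,D^2\phi\rangle \leq \Lambda$ for every admissible $\phi$. Then
\[n \, |B^n|^{\frac{1}{n}} \, \Big( \int_{\R^n} (\det A)^{\frac{1}{n-1}} \Big)^{\frac{n-1}{n}} \leq \Lambda.\]
\end{theorem}

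Theorem \ref{abp} is a dual form of an inequality of D.~Serre \cite{Serre}, in which $\Lambda = \int |\operatorname{div} A|$, and we do not regard it as new. In Section \ref{sec.abp} we derive it by the Alexandrov-Bakelman-Pucci argument which S.~Brendle \cite{Brendle} used to prove sharp Sobolev inequalities, building on work of X.~Cabr\'e \cite{Cabre}. One solves a linear Neumann problem, covers the unit ball by the gradient image of the contact set, and bounds the Jacobian by a trace. This method has been applied to Serre's inequality before, by D.~Pham. The link between divergence bounds and Kakeya-type inequalities is also known (see e.g. \cite{DP}).

We next state a version of Theorem \ref{main} which is suited to induction on the dimension. Let $R,K \geq 1$ and $0<\varepsilon \leq 1$. An $(R,K)$-wave of type $j$ and aperture $\varepsilon$ is a function $u \in L^2(\R^n)$, together with a convex $C^1$ function $P:\R^n \to \R$ called its symbol, such that:
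\begin{itemize}
\item $|\nabla P-e_j| \leq \varepsilon$, and $\nabla P$ is $K$-Lipschitz;
\item the support of $\hat{u}$ lies in $\{|P| \leq K/R\}$ and in some closed ball of radius $K$.
\end{itemize}
An $(R,K)$-density of type $j$ and aperture $\varepsilon$ is an integrable function together with a representation $\sum_\alpha |u_\alpha|^2$, where the $u_\alpha$ are countably many such waves. The symbols and the balls may depend on $\alpha$.

\begin{theorem}
\label{densities}
For each $n \geq 1$ there is a number $\varepsilon(n) \in (0,\frac{1}{2}]$ with the following property. If $\rho_j$ is an $(R,K)$-density on $\R^n$ of type $j$ and aperture $\varepsilon(n)$ for $1 \leq j \leq n$, then
\[\|\rho_1 \cdots \rho_n\|_{L^{\frac{1}{n-1}}(\R^n)} \leq C(n,K) \prod_{j=1}^n \Big( \frac{1}{R} \int_{\R^n} \rho_j \Big).\]
For $n=1$, the norm on the left is the supremum norm.
\end{theorem}

Section \ref{sec.densities} contains the proof of Theorem \ref{densities}. We apply Theorem \ref{abp} to a stress tensor of the waves, which is defined at each scale. The convex function $\phi$ acts as a virial weight, in the spirit of \cite{Planchon-Vega} and \cite{Tao}. The key point is that the pairing of the stress tensor with $D^2\phi$ is almost independent of the scale, as long as the $n$ densities have roughly the same size. Where they do not, we stop refining. At such a place, either the determinant is much larger than the product of the densities, or the dominant waves travel along a proper subspace. The first case yields a gain. In the second case the problem splits into two problems of lower dimension, as the Brascamp-Lieb inequality does along a critical subspace (cf. \cite{BCCT}). Theorem \ref{main} is deduced in Section \ref{sec.main}.

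\section{Proof of Theorem \ref{abp}}
\label{sec.abp}

The hypothesis is preserved if $A$ is multiplied by a cutoff function with values in $[0,1]$. By monotone convergence, we may therefore assume that $A$ is supported in the interior of a closed ball $Q$.

\begin{lemma}
\label{duality}
There exist a symmetric matrix-valued measure $\mathcal{B}$ and a vector-valued measure $\mu$ on $Q$ such that $\mathcal{B} \geq A \, dx$, $|\mu|(Q) \leq \Lambda$, and
\[\int \langle D^2\phi,d\mathcal{B}\rangle = \int \langle \nabla\phi,d\mu\rangle\]
for all $\phi \in C^\infty(\R^n)$.
\end{lemma}

\textbf{Proof.}
For a continuous symmetric matrix field $M$ on $Q$, let $q(M)$ be the infimum of
\[\Lambda \sup_Q |\nabla\phi| - \int_Q \langle A,D^2\phi-M\rangle\]
over all $\phi \in C^\infty(\R^n)$ with $D^2\phi \geq M$ on $Q$. Then $q$ is subadditive and positively homogeneous, and $q<\infty$.

If $\phi$ is convex on $Q$, the supremum of its tangent planes at points of $Q$ is a convex extension of $\phi|_Q$ with Lipschitz constant $\sup_Q|\nabla\phi|$. Applying the hypothesis to mollifications of this extension shows that $q(0) = 0$. In particular, $q(M) \geq -q(-M) > -\infty$.

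The Hahn-Banach theorem provides a linear functional $\ell \leq q$. For $M \geq 0$, the choice $\phi=0$ gives $\ell(-M) \leq q(-M) \leq -\int \langle A,M\rangle$. Hence $\ell$ is represented by a measure $\mathcal{B} \geq A \, dx$. In addition, $\ell(D^2\phi) \leq q(D^2\phi) \leq \Lambda \sup_Q|\nabla\phi|$ for every $\phi$. A second application of the Hahn-Banach theorem, combined with the Riesz representation theorem, produces $\mu$. \\

Let $A_t$, $\mathcal{B}_t$, $\mu_t$ be the mollifications of $A$, $\mathcal{B}$, $\mu$ at scale $t \in (0,1)$. Fix an open ball $\Omega$ which contains all their supports, and let $\eta$ be its outward normal. For $s>0$, we set
\[a := \mathcal{B}_t + s \, \mathrm{id}, \quad f := (\det a)^{\frac{1}{n-1}}, \quad Z := \int_\Omega f, \quad \Lambda' := \int_\Omega |\mu_t| + s \, |\partial\Omega|.\]

\begin{lemma}
There is a function $u \in C^2(\bar{\Omega})$ such that
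\[\langle a,D^2u\rangle - \langle \mu_t,\nabla u\rangle = \frac{\Lambda'}{Z} \, f - |\mu_t|\]
in $\Omega$ and $\langle \nabla u,\eta\rangle = 1$ on $\partial\Omega$.
\end{lemma}

\textbf{Proof.}
The Neumann problem for this operator is Fredholm of index zero on $C^{2,1/2}(\bar{\Omega})$ (cf. \cite{GT}, Section 6.7). By the maximum principle and the Hopf lemma, its kernel consists of the constants. Its range therefore has codimension one. By Lemma \ref{duality}, every $u$ satisfies
\[\int_\Omega \big( \langle a,D^2u\rangle - \langle \mu_t,\nabla u\rangle \big) = s \int_{\partial\Omega} \langle \nabla u,\eta\rangle,\]
so this linear condition characterizes the range. Our data are Lipschitz, and they satisfy the condition by the choice of $\Lambda'$. \\

Consider the contact set $U := \{x \in \Omega: |\nabla u(x)|<1, \ D^2u(x) \geq 0\}$. If $|\xi|<1$, the boundary condition forces the function $u(x)-\langle x,\xi\rangle$ to take its minimum in $\Omega$. Thus $\nabla u(U)$ contains the open unit ball. On $U$ we have $\langle a,D^2u\rangle \leq \Lambda' f/Z$, and the arithmetic-geometric mean inequality yields
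\[0 \leq \det D^2u \leq \frac{1}{\det a} \, \Big( \frac{\Lambda' f}{nZ} \Big)^n = \Big( \frac{\Lambda'}{nZ} \Big)^n f.\]
By the area formula, $|B^n| \leq (\Lambda'/n)^n \, Z^{1-n}$. Since $a \geq A_t$ and $\Lambda' \leq \Lambda+s \, |\partial\Omega|$, Theorem \ref{abp} follows by letting $s \to 0$ and then $t \to 0$.

\section{Proof of Theorem \ref{densities}}
\label{sec.densities}

For $n=1$ we take $\varepsilon(1)=\frac{1}{2}$. The Fourier support of a wave then lies in an interval of length $4K/R$, and the assertion follows from the Cauchy-Schwarz inequality. From now on, let $n \geq 2$ and suppose that the theorem holds in all lower dimensions. We put
\[\varepsilon = \varepsilon(n) := \frac{1}{10n} \min_{k<n} \varepsilon(k), \quad p := \frac{1}{n-1}, \quad \kappa := \frac{1}{10n}, \quad \delta := \frac{\kappa}{4}, \quad \theta := \frac{\delta p}{16}.\]
The letter $C$ denotes constants depending only on $n$ and $K$. The Fourier transform is normalized to be unitary, and $N(X,r)$ is the open $r$-neighborhood of a set $X$.

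An $(R,K)$-system is a tuple $\rho=(\rho_1,\dots,\rho_n)$, where $\rho_j$ is an $(R,K)$-density of type $j$ and aperture $\varepsilon$. We write
\[F[\rho] := \prod_{j=1}^n \rho_j^p, \qquad M_R[\rho] := \prod_{j=1}^n \Big( \frac{1}{R} \int \rho_j \Big)^p.\]
Our goal is the inequality $\int F[\rho] \leq C \, M_R[\rho]$. Let $\Gamma(R)$ be the least constant such that $\int F[\rho] \leq \Gamma(R) \, M_{R'}[\rho]$ for all $R' \in [1,R]$ and all $(R',1)$-systems $\rho$.

Fix a real radial Schwartz function $\beta$ such that $\int \beta^2=1$ and $\hat{\beta}$ is supported in the ball of radius $\frac{1}{2}$ about the origin. Let $\gamma$ be the convolution of $\beta^2$ with $(1+|x|)^{-n-1}$, normalized so that $\int \gamma^2=1$. Then $\gamma$ is radial and comparable to $(1+|x|)^{-n-1}$, we have $|\nabla\gamma| \leq C\gamma$, and $\hat{\gamma}$ is supported in the unit ball. We define
\[\gamma_{x,r}(y) := \gamma \Big( \frac{y-x}{r} \Big), \qquad w_r(y) := r^{-n} \, \gamma \Big( \frac{y}{r} \Big)^2.\]
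For $r \leq L$, these weights satisfy
\begin{equation}
\label{weights}
\begin{gathered}
w_r(x+y) \leq C \, (1+|y|/r)^{2n+2} \, w_r(x), \\
w_r \leq C \, (L/r)^n \, w_L, \qquad w_r * w_L \leq C \, w_L.
\end{gathered}
\end{equation}
Finally, we put $\rho_{j,r} := \rho_j * w_r$ and $F_r[\rho] := \prod_j \rho_{j,r}^p$.

\begin{lemma}
\label{basic}
Let $\rho$ be an $(R,K)$-system, and let $1 \leq r \leq R$.
\begin{itemize}
\item[(i)] $\gamma_{x,r}^2 \rho$ is an $(r,K+2)$-system with the same symbols, and we have $M_r[\gamma_{x,r}^2\rho] = r^n F_r[\rho](x)$.
\item[(ii)] $(\rho_{1,r},\dots,\rho_{n,r})$ is an $(R,K)$-system, and $\int \rho_{j,r} = \int \rho_j$.
\item[(iii)] $\rho_j \leq C \rho_{j,1}$.
\item[(iv)] $\Gamma(R) \leq C R^{np}$ and $\int F[\rho] \leq C \, \Gamma(R) \, M_R[\rho]$.
\end{itemize}
\end{lemma}

\textbf{Proof.}
Multiplication by $\gamma_{x,r}$ enlarges Fourier supports by at most $1/r$, and $|\nabla P| \leq 2$. Since $\int \gamma_{x,r}^2\rho_j = r^n\rho_{j,r}(x)$, we obtain (i). If $\{b_m\}$ is a real orthonormal basis of $L^2(\R^n)$, then $|u|^2 * w_r = \sum_m |u * (\sqrt{w_r} \, b_m)|^2$. This gives (ii). Statement (iii) is Bernstein's inequality for the functions $\gamma_{x,1}u_\alpha$.

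By (iii), $\sup \rho_j \leq C\int\rho_j$. As $np>1$, H\"older's inequality gives $\int F[\rho] \leq C \prod_j (\int \rho_j)^p$, which is the first part of (iv). For the second part, replace each wave $u(x)$ by $u(Kx)$ and its symbol by $\tilde{P}(\xi) = KP(\xi/K)$. Then $\nabla\tilde{P}$ is $1$-Lipschitz. The new Fourier support can be cut into at most $C$ pieces, each contained in a unit ball and in a set of the form $\{|\tilde{P}-c| \leq 1/R\}$. By the Cauchy-Schwarz inequality and Plancherel's theorem, each rescaled density is bounded by an $(R,1)$-density whose integral is at most $C$ times as large. \\

The stress tensor at scale $r$ of a wave $u$ with symbol $P$ is defined by
\[A_r[u](x) := r^{-n} \int \nabla P(\xi) \otimes \nabla P(\xi) \, |\widehat{\gamma_{x,r}u}(\xi)|^2 \, d\xi.\]
For a system $\rho$, we let $A_r$ be the sum of $A_r[u]$ over all the waves in $\rho_1,\dots,\rho_n$. This is a continuous field of positive semidefinite matrices.

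\begin{lemma}
\label{eigenvalues}
The $m$-th largest eigenvalue of $A_r(x)$ is at least $\frac{1}{4n}$ times the $m$-th largest of the numbers $\rho_{j,r}(x)$. In particular, $F_r[\rho] \leq C \, (\det A_r)^p$.
\end{lemma}

\textbf{Proof.}
Let $J$ be the set of indices of the $m$ largest numbers, and let $e$ be a unit vector in the span of $\{e_j: j \in J\}$. There is some $j \in J$ with $|\langle e,e_j\rangle| \geq n^{-1/2}$. Every symbol of type $j$ then satisfies $|\langle e,\nabla P\rangle| \geq \frac{1}{2} \, n^{-1/2}$, so $\langle A_r(x)e,e\rangle \geq \frac{1}{4n} \, \rho_{j,r}(x)$. Now apply the min-max principle. \\

The next lemma is a form of the wave packet decomposition.

\begin{lemma}
\label{packets}
Let $u$ be an $(R,K)$-wave, let $1 \leq L \leq R$, and put $\tau=L^{1/2}$. There are smooth nonnegative functions $H_\omega$, $\omega \in \R^n$, with the following properties, where $v=\nabla P(\omega)$.
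\begin{itemize}
\item[(i)] $\int H_\omega \, d\omega \leq C \, |u|^2 * w_\tau$.
\item[(ii)] For $r \geq \tau$,
\[\Big| A_r[u] - \int (H_\omega * w_r) \, v \otimes v \, d\omega \Big| \leq C \, \Big( \frac{\tau}{r}+\frac{1}{\tau} \Big) \, |u|^2 * w_r.\]
\item[(iii)] If $W=1$ or $W=w_L(\cdot-z)$, then $\int |\partial_v^a H_\omega| \, W \leq C L^{-a} \int H_\omega \, W$ for $a=0,1,2$.
\end{itemize}
\end{lemma}

\textbf{Proof.}
Let $\beta_\tau(y) := \tau^{-n/2}\beta(y/\tau)$. For $U \in L^2(\R^n)$, we define
\[TU(y,\omega) := (2\pi)^{-n/2} \int \beta_\tau(y-y') \, U(y') \, e^{-i\langle\omega,y'\rangle} \, dy'.\]
By Plancherel's theorem,
\[\int |TU|^2 \, d\omega = |U|^2 * \beta_\tau^2, \qquad \int |TU|^2 \, dy = |\hat{U}|^2 * |\hat{\beta}_\tau|^2.\]
We set $H_\omega(y) := |Tu(y,\omega)|^2$. Then (i) holds because $\beta_\tau^2 \leq Cw_\tau$.

To prove (ii) at a point $x$, let $g=\gamma_{x,r}$ and $U=gu$. We have
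\[|g(y)-g(y')| \leq C \, \frac{|y-y'|}{r} \, \Big( 1+\frac{|y-y'|}{r} \Big)^{n+1} g(y').\]
Plancherel's theorem in $\omega$ therefore gives
\begin{align*}
\iint |g \, Tu-TU|^2 \, d\omega \, dy
&= \iint \beta_\tau(y-y')^2 \, |g(y)-g(y')|^2 \, |u(y')|^2 \, dy' \, dy \\
&\leq C \, (\tau/r)^2 \, \|U\|_2^2.
\end{align*}
Hence $g^2 H_\omega$ and $|TU|^2$ differ by at most $C(\tau/r)\|U\|_2^2$ in $L^1(dy \, d\omega)$. The function $b = \nabla P \otimes \nabla P$ is bounded and Lipschitz, so
\[\Big| \iint b(\omega) \, |TU|^2 \, dy \, d\omega - \int b \, |\hat{U}|^2 \Big| \leq \frac{C}{\tau} \, \|U\|_2^2.\]
Since $r^{-n}\|U\|_2^2 = (|u|^2 * w_r)(x)$, we arrive at (ii).

The Fourier support of $H_\omega$ consists of differences $\xi-\xi'$, where $\xi$ and $\xi'$ lie in $\supp \hat{u}$ and within distance $1/\tau$ of $\omega$. Taylor's formula at $\omega$ shows that
\[|\langle v,\xi-\xi'\rangle| \leq |P(\xi)|+|P(\xi')|+K\tau^{-2} \leq 3K/L.\]
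Choose a Schwartz function $\psi$ on $\R$ with $\int \psi(t) \, e^{-ist} \, dt=1$ for $|s| \leq 3K$. Then
\[\partial_v^a H_\omega(y) = L^{-a} \int H_\omega(y-Ltv) \, \psi^{(a)}(t) \, dt,\]
and (iii) follows from (\ref{weights}). \\

\begin{lemma}
\label{top}
Let $\rho$ be an $(R,K)$-system, let $r \geq R^{3/4}$, and let $\phi$ be admissible. Then $\int \langle A_r,D^2\phi\rangle \leq CR^{-1}\sum_j \int \rho_j$.
\end{lemma}

\textbf{Proof.}
It is enough to treat a single wave $u$. We apply Lemma \ref{packets} with $L=R$. Since $|D^2\phi| \leq \Delta\phi$ and $\Delta\phi * w_r \leq C/r$, the error term in (ii) contributes at most
\[C \, \Big( \frac{R^{1/2}}{r}+\frac{1}{R^{1/2}} \Big) \, \frac{1}{r} \, \|u\|_2^2 \leq \frac{C}{R} \, \|u\|_2^2.\]
The main term equals
\[\iint H_\omega \, \partial_v^2(\phi * w_r) \, dy \, d\omega = -\iint \partial_v H_\omega \, \partial_v(\phi * w_r) \, dy \, d\omega.\]
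By (iii) and (i), this is also at most $CR^{-1}\|u\|_2^2$. \\

\begin{corollary}
\label{one.step}
If $\rho$ is an $(R,K)$-system and $r=R^{3/4}$, then $\int F_r[\rho] \leq C \, M_R[\rho]$.
\end{corollary}

\textbf{Proof.}
By homogeneity, we may assume that $\int\rho_j=R$ for each $j$. We then combine Lemma \ref{top}, Theorem \ref{abp}, and Lemma \ref{eigenvalues}. \\

We now compare the stress tensors at two different scales.

\begin{proposition}
\label{comparison}
Let $\rho$ be an $(R,K)$-system. Let $r \geq 1$, $s=r^{1+\kappa}$, and $L=s^{1+\kappa}$, and assume that $L \leq R$. Let $\chi$ be a smooth function with $|\nabla^a\chi| \leq CL^{-a}$ for $0 \leq a \leq 3$. Then
\[\Big| \int \chi \, \langle A_r-A_s,D^2\phi\rangle \Big| \leq C L^{-2\delta} \int_{N(\supp\chi,4L)} \Big( \sum_{j=1}^n \rho_{j,L} \Big) \, \Delta\phi\]
for every admissible $\phi$.
\end{proposition}

\textbf{Proof.}
We use a partition of unity at scale $L$ and the first inequality in (\ref{weights}). This reduces the claim to the estimate
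\begin{equation}
\label{local}
\Big| \int \chi \, \langle A_r[u]-A_s[u],D^2\phi\rangle \Big| \leq C L^{-2\delta} \, m \, (|u|^2 * w_L)(z),
\end{equation}
where $u$ is a single wave, $\chi$ is supported in $B(z,L)$, $\phi$ is smooth and convex, and $m := \int_{B(z,3L)}\Delta\phi$.

Apply Lemma \ref{packets} (ii) at the scales $r$ and $s$. Note that $r \geq L^{1-2\kappa}$. By (\ref{weights}), the two error terms are bounded on $B(z,L)$ by
\[C L^{-\frac{1}{2}+2\kappa} \, L^{2\kappa n} \, (|u|^2 * w_L)(z) \leq CL^{-\kappa} \, (|u|^2 * w_L)(z).\]
Their contribution is consistent with (\ref{local}). It remains to estimate the integral over $\omega$ of
\[J_\omega := \int \chi \, (H_\omega * h) \, \partial_v^2\phi, \qquad h := w_r-w_s.\]

After subtracting an affine function, we have $\phi(z)=0$ and $\nabla\phi(z)=0$, so $\phi \geq 0$. The divergence theorem and convexity give $\int_{\partial B(z,3L)}\phi \leq 3Lm$. As $\phi$ is subharmonic, it follows that $\phi \leq CL^{2-n}m$ on $B(z,2L)$. Using convexity once more, we obtain $|\nabla\phi| \leq CL^{1-n}m$ on $B(z,L)$. Consequently, the functions $g_a := \phi \, \partial_v^a\chi$ satisfy
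\[|g_a|+L \, |\nabla g_a| \leq CL^{2-a-n} \, m\]
for $a=0,1,2$. We claim that
\begin{equation}
\label{gain}
|g_a * h|(y) \leq C \, \frac{s}{L} \, L^{2-a} \, m \, w_L(y-z)
\end{equation}
for all $y$. If $|y-z| \leq 2L$, this holds because $\int h=0$ and $\int |x| \, |h(x)| \, dx \leq Cs$. If $|y-z|>2L$, it holds because $|h(y-x)| \leq C(s/L)^{n+2} \, w_L(y-z)$ for all $x \in B(z,L)$.

We integrate by parts twice. Since $h$ is even, this gives
\[J_\omega = \sum_{a=0}^2 \binom{2}{a} \int (g_a * h) \, \partial_v^{2-a}H_\omega.\]
By (\ref{gain}) and Lemma \ref{packets} (iii), $|J_\omega| \leq C(s/L) \, m \int H_\omega \, w_L(\cdot-z)$. We now integrate over $\omega$ and use Lemma \ref{packets} (i) and (\ref{weights}). As $s/L \leq L^{-2\delta}$, the estimate (\ref{local}) follows. \\

Our next task is to treat systems in which some of the waves travel along a subspace. We begin with an observation which is valid for any aperture.

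\begin{lemma}
\label{sections}
Write $\R^n=\R^k \times \R^{n-k}$, and let $\varrho$ be an $(R,K)$-density of type $j$. If we integrate $\varrho$ over the factor which does not contain $e_j$, we obtain an $(R,K+2n)$-density on the other factor, with the same distinguished direction $e_j$ and the same aperture.
\end{lemma}

\textbf{Proof.}
By symmetry, we may assume that $j>k$. We write $x=(y,z)$ and $\xi=(\eta,\zeta)$. Choose an orthonormal basis $\{b_m\}$ of $L^2(\R^k)$ such that each $\hat{b}_m$ is supported in a cube of side $1/R$, with center $\eta_m$. For a wave $u$ with symbol $P$, we have $\int |u(y,z)|^2 \, dy = \sum_m |u_m(z)|^2$, where $u_m(z) = \int u(y,z) \, \overline{b_m(y)} \, dy$. Each $u_m$ is an $(R,K+2n)$-wave with symbol $P(\eta_m,\cdot)$. \\

Let $1 \leq k \leq n-1$, and let $V$ be a $k$-dimensional subspace with $\dist(e_j,V) \leq 2\varepsilon$ for $j \leq k$. A system is called $(V,\mu)$-flat if every wave in $\rho_1,\dots,\rho_k$ satisfies $\dist(\nabla P,V) \leq \mu$ on its Fourier support.

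We will need a standard fact about a convex function $g$ on Euclidean space. If for each $\eta$ there is a vector $b(\eta)$ such that
\begin{equation}
\label{semiconcave}
g(\eta') \leq g(\eta)+\langle b(\eta),\eta'-\eta\rangle+\frac{K}{2} \, |\eta'-\eta|^2
\end{equation}
for all $\eta'$, then $g$ is of class $C^1$, and $\nabla g=b$ is $K$-Lipschitz.

\begin{lemma}
\label{flat.base}
If $\rho$ is a $(V,K/R)$-flat $(R,K)$-system, then $\int F[\rho] \leq C \, M_R[\rho]$.
\end{lemma}

\textbf{Proof.}
Let $\Theta$ be the linear map which sends $e_j$ to its orthogonal projection onto $V$ for $j \leq k$, and fixes $e_j$ for $j>k$. Then $\|\Theta-\mathrm{id}\| \leq 2\sqrt{n} \, \varepsilon$. We replace each wave $u$ by $u \circ \Theta$ and each symbol $P$ by $P \circ (\Theta^T)^{-1}$. The gradient of the new symbol takes values $\Theta^{-1}\nabla P$. We obtain $(R,C)$-densities of aperture $9\sqrt{n} \, \varepsilon \leq \min_{l<n}\varepsilon(l)$, and $V$ becomes $\R^k \times \{0\}$. As before, we write $x=(y,z)$ and $\xi=(\eta,\zeta)$.

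Consider a wave $u$ of type $j \leq k$, and let $(\eta_0,\zeta_0)$ be the center of its ball. On $\supp\hat{u}$, we have $|P|+|\nabla_\zeta P| \leq C/R$ and $|\zeta-\zeta_0| \leq C$. We define
\[\tilde{P}(\eta) := \min_{\zeta'} \Big( P(\eta,\zeta')+\frac{1}{R} \, |\zeta'-\zeta_0|^2 \Big).\]
This function is convex. If the minimum is attained at $\zeta^*$, then $\tilde{P}$ satisfies (\ref{semiconcave}) with $b(\eta)=\nabla_\eta P(\eta,\zeta^*)$ and with $C$ in place of $K$. Hence $\tilde{P}$ is a symbol of type $j$ on $\R^k$.

Let $(\eta,\zeta) \in \supp\hat{u}$. Taking $\zeta'=\zeta$ shows that $\tilde{P}(\eta) \leq C/R$. On the other hand, the convexity of $P$ implies
\[P(\eta,\zeta') \geq -\frac{C}{R}-\frac{C}{R} \, |\zeta'-\zeta|\]
for all $\zeta'$, and so $\tilde{P}(\eta) \geq -C/R$. Therefore, $u(\cdot,z)$ is an $(R,C)$-wave on $\R^k$ for each $z$.

Put $a_j(z) := \int \rho_j(y,z) \, dy$ for $1 \leq j \leq n$. H\"older's inequality and Theorem \ref{densities} in dimension $k$ give
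\begin{align*}
\|(\rho_1 \cdots \rho_n)(\cdot,z)\|_{L^{\frac{1}{n-1}}}
&\leq \|(\rho_1 \cdots \rho_k)(\cdot,z)\|_{L^{\frac{1}{k-1}}} \prod_{j>k} a_j(z) \\
&\leq CR^{-k} \prod_{j=1}^n a_j(z)
\end{align*}
for almost every $z$. By Lemma \ref{sections}, Theorem \ref{densities} in dimension $n-k$ applies to $a_{k+1},\dots,a_n$. Thus
\begin{align*}
\|a_1 \cdots a_n\|_{L^{\frac{1}{n-1}}}
&\leq \|a_{k+1} \cdots a_n\|_{L^{\frac{1}{n-k-1}}} \prod_{j \leq k} \int a_j \\
&\leq CR^{k-n} \prod_{j=1}^n \int \rho_j.
\end{align*}
The lemma follows from these two estimates. \\

\begin{proposition}
\label{flat}
Let $0<t \leq 1$. If $\rho$ is a $(V,KR^{-t})$-flat $(R,K)$-system, then $\int F[\rho] \leq C(n,K,t) \, M_R[\rho]$.
\end{proposition}

\textbf{Proof.}
We perform finitely many steps of an induction on scales, of the kind used in \cite{BCT}. The case $t=1$ is Lemma \ref{flat.base}. It suffices to deduce the assertion for $t$ from the assertion for $t'=\min\{1,\frac{4}{3}t\}$ and all $K$.

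Let $r=R^{3/4}$. For each $x$, the system $\gamma_{x,r}^2\rho$ is an $(r,3K)$-system. It is $(V,3Kr^{-t'})$-flat, since $KR^{-t}+K/r \leq 3Kr^{-t'}$. By Lemma \ref{basic} (i), $\int F[\gamma_{x,r}^2\rho] \leq C(n,K,t) \, r^n F_r[\rho](x)$. If we integrate over $x$, the left hand side becomes a constant multiple of $r^n\int F[\rho]$. We conclude by means of Corollary \ref{one.step}. \\

For the remainder of this section, $\rho$ is an $(R,1)$-system with $\int\rho_j=R$ for each $j$, and $C$ depends only on $n$. We abbreviate $F=F[\rho]$ and $F_r=F_r[\rho]$. We denote by $\bar{F}_r(x)$ the mean value of $F$ over $B(x,r)$.

\begin{proposition}
\label{unbalanced}
Let $\varepsilon^{-1/\theta} \leq L \leq R$, and let $z$ be a point with
\[\min_j \rho_{j,L}(z) \leq L^{-\delta/2} \max_j \rho_{j,L}(z).\]
If $1 \leq r \leq L$ and $G \subset B(z,L)$ is measurable, then
\[\int_G \bar{F}_r \leq C\int_G F_r + C \, \Gamma(R) \, L^{n-2\theta p} \, (\det A_L(z))^p.\]
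\end{proposition}

\textbf{Proof.}
Let $\tilde{\rho} := \gamma_{z,L}^2\rho$. This is an $(L,3)$-system. We have $\tilde{\rho}_j \leq C\rho_j$ everywhere and $\rho_j \leq C\tilde{\rho}_j$ on $B(z,2L)$. Put $m_j := \rho_{j,L}(z)>0$, so that $\int\tilde{\rho}_j=L^nm_j$.

Suppose first that $\det A_L(z) \geq L^{4\theta} \, m_1 \cdots m_n$. In this case, Lemma \ref{basic} gives
\[\int_G \bar{F}_r \leq C\int F[\tilde{\rho}] \leq C \, \Gamma(R) \, L^nF_L(z) \leq C \, \Gamma(R) \, L^{n-4\theta p} \, (\det A_L(z))^p,\]
and we are done.

Suppose next that $\det A_L(z) < L^{4\theta} \, m_1 \cdots m_n$. After permuting the coordinates, we have $m_1 \geq \dots \geq m_n$. Since $\delta p/2=8\theta$, there is an index $k \leq n-1$ with $m_{k+1} \leq L^{-8\theta}m_k$. Let $\lambda_1 \geq \dots \geq \lambda_n$ be the eigenvalues of $A_L(z)$. By Lemma \ref{eigenvalues}, $\lambda_j \geq \frac{1}{4n} \, m_j$ for each $j$. The upper bound for the determinant then implies
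\[\lambda_{k+1} \leq CL^{4\theta}m_{k+1} \leq CL^{-4\theta}m_k.\]
Let $V$ be the span of eigenvectors corresponding to $\lambda_1,\dots,\lambda_k$. For $j \leq k$, let $U_\alpha=\gamma_{z,L}u_\alpha$ be the waves in $\tilde{\rho}_j$, and let $P_\alpha$ be their symbols. Taking the trace of $A_L(z)$ over $V^\perp$, we obtain
\begin{equation}
\label{variance}
\sum_\alpha \int \dist(\nabla P_\alpha,V)^2 \, |\hat{U}_\alpha|^2 \leq nL^n\lambda_{k+1} \leq CL^{-4\theta}\int\tilde{\rho}_j.
\end{equation}

We write $U_\alpha=U_\alpha'+U_\alpha''$, where $\hat{U}_\alpha'$ is the restriction of $\hat{U}_\alpha$ to the set $\{\dist(\nabla P_\alpha,V) \leq L^{-\theta}\}$. For $j \leq k$, we put $\rho_j' := \sum_\alpha|U_\alpha'|^2$ and $\rho_j'' := \sum_\alpha|U_\alpha''|^2$. For $j>k$, we put $\rho_j' := \tilde{\rho}_j$ and $\rho_j'' := 0$. These are $(L,3)$-densities, and $\int\rho_j' \leq \int\tilde{\rho}_j$. By (\ref{variance}), $\int\rho_j'' \leq CL^{-2\theta}\int\tilde{\rho}_j$.

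Let $\mathcal{S}$ be the finite set of systems whose $j$-th entry is one of $\tilde{\rho}_j,\rho_j',\rho_j''$ for each $j$, and is $\rho_j''$ for at least one $j$. By Lemma \ref{basic} (ii) and (iv), each $\varrho \in \mathcal{S}$ satisfies
\begin{equation}
\label{small}
\int F[\varrho]+\int F_r[\varrho] \leq C \, \Gamma(R) \, L^{n-2\theta p} \, F_L(z).
\end{equation}
Since $\tilde{\rho}_j \leq 2\rho_j'+2\rho_j''$ and $\rho_j' \leq 2\tilde{\rho}_j+2\rho_j''$, we have
\begin{equation}
\label{split}
F[\tilde{\rho}] \leq CF[\rho']+C\sum_{\varrho \in \mathcal{S}}F[\varrho], \qquad F_r[\rho'] \leq CF_r+C\sum_{\varrho \in \mathcal{S}}F_r[\varrho].
\end{equation}

Finally, we claim that
\begin{equation}
\label{near}
\int_{B(x,r)}F[\rho'] \leq Cr^nF_r[\rho'](x)
\end{equation}
for all $x$. This is trivial if some $\rho_j'$ vanishes identically. Otherwise, $\dist(e_j,V) \leq \varepsilon+L^{-\theta} \leq 2\varepsilon$ for $j \leq k$. Moreover, $\gamma_{x,r}^2\rho'$ is an $(r,5)$-system. It is $(V,5r^{-\theta})$-flat, since $L^{-\theta}+r^{-1} \leq 2r^{-\theta}$. Hence (\ref{near}) follows from Proposition \ref{flat}.

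We now average the first inequality in (\ref{split}) over $B(x,r)$, and apply (\ref{near}) and the second inequality in (\ref{split}). We then integrate over $x \in G$. In view of (\ref{small}) and Lemma \ref{eigenvalues}, this proves the proposition. \\

We turn to the stopping construction. Let $r_0$ be a large number, to be fixed in terms of $n$, and let $r_{i+1} := r_i^{1+\kappa}$. The constants $C$ below do not depend on $r_0$. We require $r_0^\kappa \geq 20$, so that $r_{i+1} \geq 20r_i$. Assume that $R \geq r_2$, and define $I \geq 1$ by $r_{I+1} \leq R<r_{I+2}$. Then $r_I \geq R^{3/4}$. For $2 \leq l \leq I+1$, let
\[Z_l := \Big\{ x \in \R^n: \min_j\rho_{j,r_l}(x)<r_l^{-\delta}\max_j\rho_{j,r_l}(x) \Big\}.\]
We put $D_I=D_{I+1}=\emptyset$ and $\chi_I=\chi_{I+1}=1$. For $i=I-1,\dots,0$, we define
\[D_i := N(D_{i+1} \cup Z_{i+2},10r_{i+2}).\]
By mollifying a characteristic function, we obtain a smooth function $\chi_i$ with values in $[0,1]$ such that $|\nabla^a\chi_i| \leq Cr_{i+2}^{-a}$ for $a \leq 3$, $\chi_i=1$ outside $D_i$, and $\chi_i=0$ on $N(D_{i+1} \cup Z_{i+2},8r_{i+2})$. The sets $D_i$ decrease as $i$ increases, and
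\begin{equation}
\label{location}
D_i \subset \bigcup_{l \geq i+2}N(Z_l,11r_l).
\end{equation}
Note that $\chi_{i+1}=1$ wherever $\chi_i>0$. Hence the functions $\omega_0 := \chi_0$ and $\omega_i := \chi_i-\chi_{i-1}$, $1 \leq i \leq I$, are nonnegative and add up to $1$. At each point, at most two of them are nonzero. We define
\[\mathcal{A}_i := \chi_iA_{r_i}+\sum_{i<l \leq I}\omega_lA_{r_l}\]
for $0 \leq i \leq I+1$.

\begin{lemma}
\label{carleson}
We have $\int(\det\mathcal{A}_i)^p \leq C$ for $0 \leq i \leq I+1$.
\end{lemma}

\textbf{Proof.}
Let $\phi$ be admissible, and put $\Lambda_i := \int\langle\mathcal{A}_i,D^2\phi\rangle$. These numbers are finite, since $\Delta\phi * w_r \leq C/r$. By Lemma \ref{top}, $\Lambda_I$ and $\Lambda_{I+1}$ are at most $C$.

Let $i \leq I-1$ and $L=r_{i+2}$. The set $X := N(\supp\chi_i,4L)$ does not meet $Z_{i+2}$ or $D_{i+2}$. On $X$, Lemma \ref{eigenvalues} therefore gives
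\[\Big( \sum_j\rho_{j,L} \Big) \, \mathrm{id} \leq CL^\delta A_L \leq CL^\delta\mathcal{A}_{i+2}.\]
Since $\mathcal{A}_i-\mathcal{A}_{i+1}=\chi_i \, (A_{r_i}-A_{r_{i+1}})$, Proposition \ref{comparison} implies
\[\Lambda_i \leq \Lambda_{i+1}+Cr_{i+2}^{-\delta} \, \Lambda_{i+2}.\]
The product $\prod_i(1+Cr_{i+2}^{-\delta})$ is bounded by a constant depending only on $n$. Thus $\Lambda_i \leq C$ for all $i$ and all admissible $\phi$, and we may apply Theorem \ref{abp}. \\

We are now in a position to finish the proof. For $0 \leq i \leq I$, let $G_i := \{\omega_i \geq \frac{1}{4}\}$. On $G_i$ we have $\mathcal{A}_0 \geq \frac{1}{4}A_{r_i}$, and each point lies in at most two of these sets. Lemmas \ref{eigenvalues} and \ref{carleson} give
\begin{equation}
\label{model}
\sum_{i=0}^I\int_{G_i}F_{r_i} \leq C.
\end{equation}
For each point $y$, there is an index $i$ with $\omega_i(y) \geq \frac{1}{2}$. Since $|\nabla\omega_i| \leq C/r_{i+1}$, we have $B(y,r_i) \subset G_i$ if $r_0$ is large. By Fubini's theorem,
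\begin{equation}
\label{cover}
\int F \leq \sum_{i=0}^I\int_{G_i}\bar{F}_{r_i}.
\end{equation}
Lemma \ref{basic} (iii) and (\ref{weights}) imply $\bar{F}_{r_0} \leq Cr_0^{n^2p}F_{r_0}$. Hence the term with $i=0$ is at most $Cr_0^{n^2p}$.

To estimate the other terms, we introduce the disjoint sets
\[X_l := N(Z_l,20r_l) \setminus \bigcup_{l'>l}N(Z_{l'},20r_{l'}), \qquad 2 \leq l \leq I+1.\]
If $i \geq 1$, then $\chi_{i-1}<1$ on $G_i$, so $G_i \subset D_{i-1}$. By (\ref{location}), $G_i \subset \bigcup_{l>i}X_l$.

Fix $l>i \geq 1$, put $L=r_l$, and let $z \in N(X_l,L)$. Then $z$ lies within distance $21L$ of $Z_l$. By (\ref{weights}), the hypotheses of Proposition \ref{unbalanced} hold at $z$ if $r_0$ is large. Moreover, $\dist(z,Z_{l'}) \geq 19r_{l'}$ for all $l'>l$. By (\ref{location}), $z \notin D_l$, and consequently $A_L(z) \leq \mathcal{A}_l(z)$. We apply Proposition \ref{unbalanced} with $r=r_i$ and $G=G_i \cap X_l \cap B(z,L)$, integrate over $z \in N(X_l,L)$, and divide by $|B^n| \, L^n$. Using Lemma \ref{carleson}, we obtain
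\[\int_{G_i \cap X_l}\bar{F}_{r_i} \leq C\int_{G_i \cap X_l}F_{r_i}+C \, \Gamma(R) \, r_l^{-2\theta p}.\]
We sum over $l$ and $i$, and use (\ref{model}) and (\ref{cover}). The result is
\[\int F \leq Cr_0^{n^2p}+C \, \Gamma(R)\sum_{l \geq 2}l \, r_l^{-2\theta p}.\]

The last sum tends to zero as $r_0 \to \infty$. We can therefore fix $r_0$, depending only on $n$, so that
\[\int F \leq C(n)+\frac{1}{2} \, \Gamma(R).\]
After increasing $C(n)$, this also holds for $R<r_2$, by Lemma \ref{basic} (iv). Our normalization means that $M_R[\rho]=1$. Since $\Gamma$ is nondecreasing, it follows by homogeneity that $\Gamma(R) \leq C(n)+\frac{1}{2} \, \Gamma(R)$ for all $R \geq 1$. As $\Gamma(R)$ is finite, $\Gamma(R) \leq 2C(n)$. Lemma \ref{basic} (iv) now gives Theorem \ref{densities} for every $K$.

\section{Proof of Theorem \ref{main}}
\label{sec.main}

We first represent small pieces of the hypersurfaces by symbols.

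\begin{lemma}
\label{symbols}
Let $S$ be convex, let $\xi_0 \in S$, and let $\varepsilon'>0$. There exist a unit normal $\nu$ at $\xi_0$ and a convex function $P:\R^n \to \R$ with Lipschitz gradient such that $|\nabla P-\nu| \leq \varepsilon'$ on $\R^n$, and $P=0$ on a neighborhood of $\xi_0$ in $S$.
\end{lemma}

\textbf{Proof.}
In suitable orthonormal coordinates $(\eta,\xi_n)$ centered at $\xi_0$, the hypersurface is locally given by $\xi_n=h(\eta)$. Here $h$ is a convex $C^2$ function on a ball $\{|\eta|<4t\}$, with $h(0)=0$ and $\nabla h(0)=0$. Let $\chi$ be a smooth cutoff function which equals $1$ for $|\eta| \leq 2t$ and vanishes for $|\eta| \geq 3t$. If $\lambda$ is large, then
\[h_1(\eta) := \chi(\eta) \, h(\eta)+\lambda \, (|\eta|-t)_+^2\]
is a nonnegative convex function on $\R^{n-1}$ with Lipschitz gradient. We define
\[h_2(\eta) := \min_{a \in \R^{n-1}}\big( h_1(\eta-a)+\varepsilon' \, |a| \big).\]
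This function is convex and $\varepsilon'$-Lipschitz. It inherits an inequality of the form (\ref{semiconcave}) from $h_1$, so its gradient is Lipschitz. It agrees with $h_1$ wherever $|\nabla h_1| \leq \varepsilon'$, and hence with $h$ near $0$. The function $P=h_2(\eta)-\xi_n$ has the required properties. \\

Given unit normals $\nu_j$ at points of $S_j$, let $\Theta$ be a linear map which sends $e_j$ to $\nu_j$ for $j \leq k$, and sends $e_{k+1},\dots,e_n$ to an orthonormal basis of the orthogonal complement of $\nu_1,\dots,\nu_k$. By compactness and transversality, $\|\Theta^{-1}\|$ is bounded independently of these choices. We fix $\varepsilon'$ so that $\|\Theta^{-1}\| \, \varepsilon' \leq \varepsilon(k)$ in all cases.

We cover each $S_j$ by finitely many neighborhoods as in Lemma \ref{symbols}, each of which is a graph of bounded slope. After decomposing $f_j$ accordingly, we may assume that $f_j$ is supported in one of them. Let $\nu_j$ and $P_j$ be the associated normal and convex function, and let $\Theta$ be as above. For $R \geq 1$, we define
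\[u_j(x) := \gamma(x/R) \, (E_{S_j}f_j)(\Theta x).\]
Then $u_j$ is an $(R,K)$-wave of type $j$ and aperture $\varepsilon(k)$, with symbol $P_j \circ (\Theta^T)^{-1}$. The number $K$ does not depend on $R$ or $f_j$. By Plancherel's theorem, the $L^2$ norm of $E_{S_j}f_j$ on each hyperplane orthogonal to $\nu_j$ is at most $C\|f_j\|_2$. Consequently, $\|u_j\|_2^2 \leq CR \, \|f_j\|_2^2$.

If $k=n$, we put $\rho_j := |u_j|^2$. If $k<n$, we write $x=(y,z) \in \R^k \times \R^{n-k}$ and put $\rho_j(y) := \int|u_j(y,z)|^2 \, dz$. By Lemma \ref{sections}, this is an $(R,K+2n)$-density on $\R^k$. In this case, H\"older's inequality and Bernstein's inequality in the variable $z$ give
\[\int\prod_{j=1}^k|u_j(y,z)|^{\frac{2}{k-1}} \, dz \leq \prod_{j=1}^k\|u_j(y,\cdot)\|_{L^{\frac{2k}{k-1}}}^{\frac{2}{k-1}} \leq C\prod_{j=1}^k\rho_j(y)^{\frac{1}{k-1}}.\]
In either case, Theorem \ref{densities} in dimension $k$ yields
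\[\int_{\R^n}\prod_{j=1}^k|u_j|^{\frac{2}{k-1}} \leq C\prod_{j=1}^k\Big( \frac{1}{R} \, \|u_j\|_2^2 \Big)^{\frac{1}{k-1}} \leq C\prod_{j=1}^k\|f_j\|_2^{\frac{2}{k-1}},\]
with a constant independent of $R$. Since $\gamma(0)>0$, Theorem \ref{main} follows from Fatou's lemma as $R \to \infty$.

\end{document}
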